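\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Int}{int}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}

\begin{document}

\title[Foliations of Euclidean spaces by tori]{Volume-preserving foliations of Euclidean spaces by tori of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\R^n$ carries a smooth, locally free, volume-preserving action of $\R^k$ with all orbits compact if and only if $k\leq n-2$. In particular, every Euclidean space of dimension at least three is smoothly foliated by tori of codimension two. This settles the codimension left open by Vogt's constructions of foliations of Euclidean spaces with compact leaves. As an application of the method, we show that the product of any manifold with $\R^3$ has a smooth foliation of codimension two with all leaves compact.
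\end{abstract}

\maketitle

\section{Introduction and results}

A foliation is \emph{compact} if each of its leaves is compact. The basic examples are fiber bundles with compact fibers and the orbit decompositions of locally free torus actions. Neither occurs on a Euclidean space. Borel and Serre \cite{BS} showed that $\R^n$ cannot be fibered by compact connected manifolds of positive dimension, and by Smith theory every torus action on $\R^n$ has a fixed point \cite{Br}.

A general compact foliation differs from these examples in that the volume of its leaves need not be locally bounded. Reeb \cite{Re} observed this for a flow on an open $3$-manifold, and Sullivan \cite{Su} for a flow on a closed $5$-manifold. Codimension two is the borderline case. On a closed manifold, a compact foliation of codimension two is always a Seifert fibration, by work of Epstein \cite{E1}, Edwards, Millett and Sullivan \cite{EMS}, and Vogt \cite{V1}. It is therefore natural to ask how much of this rigidity survives on open manifolds, and first of all on $\R^n$.

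Epstein \cite{E2} asked whether $\R^3$ can be foliated by circles. Vogt answered this in the topological category.

\begin{theorem}[Vogt \cite{V2}]
\label{TH:VOGT}
There is a $C^0$ foliation of $\R^3$ all of whose leaves are circles.
\end{theorem}

In \cite{V3}, Vogt went on to construct differentiable compact foliations of Euclidean spaces in codimension at least three. Codimension one is impossible for elementary reasons (see Lemma \ref{L:CODIM_ONE}). This leaves codimension two, where, as far as we know, no example of class $C^1$ has been published in any dimension.

Our main result settles this case in all dimensions, and shows that the foliation can be required to come from a volume-preserving group action. Recall that an action is \emph{locally free} if its isotropy groups are discrete. Throughout, smooth means $C^\infty$.

\begin{theorem}
\label{TH:MAIN}
For positive integers $n$ and $k$, the following are equivalent:
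\begin{enumerate}
\item $k\leq n-2$.
\item $\R^n$ has a smooth foliation whose leaves are compact and $k$-dimensional.
\item There is a smooth, locally free action of $\R^k$ on $\R^n$ that preserves Lebesgue measure and has only compact orbits.
\end{enumerate}
\end{theorem}

The orbits in (3) are $k$-tori. Thus $\R^n$ carries $n-2$ commuting, pointwise independent, divergence-free vector fields which foliate it by tori of codimension two. For $n=4$ no other leaves are possible, since the leaves of a foliation of a contractible manifold are parallelizable. For $n=3$ we obtain a smooth, nowhere vanishing magnetic field all of whose field lines are closed. The construction uses flat functions, and we make no claim about real analytic foliations.

The method also allows other leaves and other ambient manifolds.

\begin{theorem}
\label{TH:OTHER}
The following hold:
\begin{enumerate}
\item Let $n\geq 4$ and let $\Sigma_1,\Sigma_2,\ldots$ be closed, connected, smooth hypersurfaces of $\R^{n-2}$, not necessarily distinct. Then $\R^n$ has a smooth foliation whose leaves have exactly the diffeomorphism types of the manifolds $S^1\times\Sigma_i$.
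\item For every smooth manifold $W$ without boundary, $W\times\R^3$ has a smooth compact foliation of codimension two.
\end{enumerate}
In both cases the foliation is the kernel of a closed $2$-form of rank two.
\end{theorem}

For example, $\R^n$ is foliated by copies of $S^1\times S^{n-3}$ for $n\geq4$, and $\R^5$ is foliated by copies of the product of a circle with any given closed orientable surface.

Our manifolds are infinite chains of trivially foliated pieces, separated by walls consisting of compact leaves. The plan of assembling $\R^3$ from infinitely many open solid tori separated by annuli of leaves goes back to Vogt \cite{V2}, and leaves spiraling along such an annulus appear in Reeb's example \cite{Re}. Two further ingredients are needed here. The first is a wall whose holonomy is area-preserving and oscillates infinitely often. The oscillation allows one side of the wall to be embedded in the next piece so that a circle factor of the leaves becomes null-homotopic. The second is a cyclic shift of the circle factors from each piece to the next. It kills the factors one at a time, while respecting the commuting vector fields.

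The paper is organized as follows. Section \ref{S:PRELIM} collects the facts on foliations and volume forms that we use. In Section \ref{S:MODEL} we construct the three-dimensional model of a wall. In Section \ref{S:CHAINS} we glue copies of this model and determine the resulting manifold. Theorem \ref{TH:MAIN} is proved in Section \ref{S:ACTIONS} and Theorem \ref{TH:OTHER} in Section \ref{S:OTHER}.

\section{Compact foliations and volume forms}
\label{S:PRELIM}

We write $\T=\R/2\pi\Z$, and regard the interval $(0,2)$ as a subset of $\T$. The standard area form of $\R^2=\mathbb{C}$ is denoted by $\sigma$. An \emph{open embedding} is a diffeomorphism onto an open subset. The three lemmas in this section are standard, and we include their short proofs.

\begin{lemma}
\label{L:CODIM_ONE}
For $n\geq2$, there is no smooth compact foliation of codimension one on $\R^n$.
\end{lemma}

\begin{proof}
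Suppose that there is one. By the Jordan--Brouwer theorem, each leaf $L$ bounds a compact region $K(L)$, which is a union of leaves. If a leaf $L'$ lies in $\Int K(L)$, then $K(L')\subset\Int K(L)$, because $\R^n\setminus\Int K(L)$ is connected, unbounded and disjoint from $L'$. The intersection of a totally ordered family of these regions is non-empty and is a union of leaves, so it contains one of the regions. By Zorn's lemma there is a minimal region. Any leaf in its interior contradicts minimality.
\end{proof}

If $\omega$ is a closed $2$-form of constant rank two, then $\ker\omega$ is integrable and defines a foliation of codimension two.

\begin{lemma}
\label{L:VOLUME}
Let $\omega$ be a closed $2$-form of rank two on a manifold of dimension $k+2$. Let $X_1,\ldots,X_k$ be commuting vector fields which form a basis of $\ker\omega$ at every point, and let $\xi_1,\ldots,\xi_k$ be $1$-forms with $\xi_a(X_b)=\delta_{ab}$. Then
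\[
\mu=\omega\wedge\xi_1\wedge\cdots\wedge\xi_k
\]
is a volume form which does not depend on the choice of the $\xi_a$, and $L_{X_b}\mu=0$ for all $b$.
\end{lemma}

\begin{proof}
The form $\omega$ is non-degenerate modulo $\ker\omega$, so $\mu$ vanishes nowhere. If a $1$-form $\alpha$ vanishes on $\ker\omega$, then $\omega\wedge\alpha=0$. This proves the independence of the choices. Moreover, $L_{X_b}\omega=0$ by Cartan's formula, and $(L_{X_b}\xi_a)(X_c)=-\xi_a([X_b,X_c])=0$. Hence $\omega\wedge L_{X_b}\xi_a=0$, and so $L_{X_b}\mu=0$.
\end{proof}

We will recognize Euclidean space by the following criterion, which is valid in every dimension.

\begin{lemma}
\label{L:UNION}
Let $M$ be a smooth $n$-manifold in which every compact set is contained in an open set diffeomorphic to $\R^n$. Then $M$ is diffeomorphic to $\R^n$.
\end{lemma}

\begin{proof}
Let $B_m\subset\R^n$ be the closed ball of radius $m$. There are smooth embeddings $a_m:B_m\to M$ whose images cover $M$, each image lying in the interior of the next. After composing $a_{m+1}$ with a reflection, we may assume that $a_{m+1}^{-1}\circ a_m$ preserves orientation. By the disk theorem \cite{P}, this embedding of $B_m$ in $\Int B_{m+1}$ extends to a diffeomorphism of $B_{m+1}$. Composing $a_{m+1}$ with it, we arrange inductively that $a_{m+1}|_{B_m}=a_m$. The union of the $a_m$ is a diffeomorphism $\R^n\to M$.
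\end{proof}

Finally, we need the following special case of the extension of Moser's theorem to open manifolds. It applies because $\R^n$ has only one end.

\begin{theorem}[Greene and Shiohama \cite{GS}]
\label{TH:GS}
For $n\geq2$, every smooth volume form of infinite total volume on $\R^n$ is the pullback of the standard volume form by a diffeomorphism.
\end{theorem}

\section{The local model}
\label{S:MODEL}

In this section we construct a closed $2$-form on the product of a strip with a circle. Its kernel has closed leaves on one side of a wall and spiraling leaves on the other. We then embed the spiraling side into the closed side.

The embedding comes from a family of annuli which travels to infinity in the plane by expanding and contracting. Put $h(z)=|z|^2/2$ and $D(a)=\{z\in\R^2: h(z)\leq a\}$.

\begin{lemma}
\label{L:ANNULI}
There are a smooth function $g:\R\to[3,\infty)$ of period $1$, a constant $r>0$, and a smooth map $\Phi:\Omega\to\R^2$, where
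\[
\Omega=\{(z,s)\in\R^2\times\R : |4^{s}h(z)-g(s)|<2\},
\]
with the following properties:
\begin{enumerate}
\item For each $s$, the map $\Phi(\cdot,s)$ is an embedding which preserves $\sigma$.
\item $\partial\Phi/\partial s=0$.
\item If $m=\lfloor s\rfloor$, then $\Phi(z,s)\in[-4^{-m}r,4^{-m}r]\times[-m-r,-m+r]$.
\end{enumerate}
\end{lemma}

Property (2) does not say that $\Phi$ is a function of $z$ alone, since the set of $s$ with $(z,s)\in\Omega$ may be disconnected.

\begin{proof}
Let $A(x,y)=(x/4,\,y-1)$. The affine map $z\mapsto A(2z)$ sends $(x,y)$ to $(x/2,\,2y-1)$, so it is a composition of time-one maps of two Hamiltonian flows. Cutting off the Hamiltonians outside a large disk, we obtain a diffeomorphism $\varphi$ of $\R^2$ and a number $\rho>5$ such that $\varphi^*\sigma=\sigma$ and
\[
\varphi(z)=A(2z)\ \text{ on } D(5),\qquad \varphi(z)=z\ \text{ outside } D(\rho).
\]
Choose $g$ smooth and of period $1$, with $3\leq g\leq4\rho+3$, equal to $3$ near $\Z$ and to $4\rho+3$ near $\Z+\frac12$.

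For $m\in\Z$ define
\[
P_m(z)=A^m(2^mz),\qquad Q_m(z)=A^m(\varphi(2^mz)).
\]
These are diffeomorphisms of $\R^2$ preserving $\sigma$. Since $h(2^mz)=4^mh(z)$, we have
\begin{equation}
\label{EQ:MATCH}
\begin{aligned}
Q_m(z)&=P_m(z) &&\text{if } 4^mh(z)>\rho,\\
Q_m(z)&=P_{m+1}(z) &&\text{if } 4^mh(z)\leq5.
\end{aligned}
\end{equation}
For $(z,s)\in\Omega$ set
\[
\Phi(z,s)=
\begin{cases}
P_m(z) & \text{if } m\leq s\leq m+\frac12,\\
Q_m(z) & \text{if } m+\frac12<s<m+1.
\end{cases}
\]
Property (1) is clear. If $(z,s)\in\Omega$ and $s$ is close to $m+\frac12$, then
\[
4^mh(z)>4^{m-s}(4\rho+1)>\rho.
\]
If $s$ is close to $m+1$, then $4^mh(z)<5\cdot4^{m-s}<5$. By \eqref{EQ:MATCH}, the two formulas for $\Phi$ agree on a neighborhood of each point of $\Omega$ at which the definition changes. Hence $\Phi$ is smooth and satisfies (2).

Finally, if $(z,s)\in\Omega$ and $m=\lfloor s\rfloor$, then $2^mz\in D(4\rho+5)$. This disk is invariant under $\varphi$, and $A^m(x,y)=(4^{-m}x,\,y-m)$. Thus (3) holds with $r$ the radius of the disk.
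\end{proof}

By (3), we can fix $s_0$ so that $\Phi(z,s)\in(-1,1)\times(-\infty,-2)$ whenever $s\geq s_0$. For $y>0$ put
\[
s(y)=s_0+1/y,\qquad \varepsilon(y)=4^{-s(y)},
\]
and define $H:(-2,2)\times\R\to\R$ by
\[
H(x,y)=
\begin{cases}
\varepsilon(y)\,\bigl(g(s(y))+x\bigr) & \text{if } y>0,\\
0 & \text{if } y\leq0.
\end{cases}
\]
As $y\to0^+$, each derivative of $g(s(y))$ grows at most polynomially in $1/y$, while each derivative of $\varepsilon$ decays exponentially in $1/y$. Therefore $H$ is smooth. For $y>0$ we have $H>0$ and $H_x=\varepsilon(y)$.

On $(-2,2)\times\R\times\T$, with coordinates $(x,y,t)$, consider
\begin{equation}
\label{EQ:OMEGA}
\omega=dx\wedge dy-dH\wedge dt,\qquad Z=\partial_t-H_y\,\partial_x+H_x\,\partial_y.
\end{equation}
The form $\omega$ is closed and has rank two, and its kernel is spanned by $Z$. At all points with $y\leq0$ we have $\omega=dx\wedge dy$ and $Z=\partial_t$. We call $\{y=0\}$ the \emph{wall}.

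\begin{proposition}
\label{PROP:MODEL}
There is a smooth map
\[
p:(-2,2)\times(0,2)\times\T\longrightarrow(-1,1)\times(-\infty,-2)
\]
such that the following hold:
\begin{enumerate}
\item $p^*\sigma=\omega$. In particular, $dp(Z)=0$.
\item For each $y$, the restriction of $p$ to $(-2,2)\times\{y\}\times\T$ is an embedding.
\item The second coordinate of $p(x,y,t)$ tends to $-\infty$ as $y\to0$, uniformly in $x$ and $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tau(y)$ be a primitive of $1/\varepsilon(y)$ on $(0,2)$. Put
\[
\psi=\tau(y)-t\in\T,\qquad z=\sqrt{2H}\,e^{i\psi}.
\]
Then $4^{s(y)}h(z)-g(s(y))=x$. Hence $(z,s(y))\in\Omega$, and for fixed $y$ the map $(x,t)\mapsto z$ is a diffeomorphism onto an annulus. Define
\[
p(x,y,t)=\Phi(z,s(y)).
\]
Properties (2) and (3) follow from Lemma \ref{L:ANNULI}(1) and (3), respectively. By Lemma \ref{L:ANNULI}(1) and (2),
\[
p^*\sigma=z^*\sigma=dH\wedge d\psi=\frac{H_x}{\varepsilon}\,dx\wedge dy-dH\wedge dt=\omega.
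\]
Since $\omega$ has rank two, $p$ is a submersion with $\ker dp=\ker\omega$.
\end{proof}

From now on we use the strip and the rectangle
\[
S=(-1,1)\times(-\infty,1),\qquad S^+=(-1,1)\times(0,1).
\]
We write $w=(x,y)$ for a point of $S$. The next lemma will be used to match the speeds of vector fields when we glue.

\begin{lemma}
\label{L:SPEED}
There is a smooth function $f:S\times\T\to(0,\infty)$, equal to $1$ on $\{y\geq-2\}$, such that
\[
f(p(x,y,t),y)=\varepsilon(y)\qquad\text{for all } (x,y,t)\in S^+\times\T.
\]
\end{lemma}

\begin{proof}
By Proposition \ref{PROP:MODEL}(2), the map $j(x,y,t)=(p(x,y,t),y)$ is an open embedding of $(-2,2)\times(0,2)\times\T$ in $S\times\T$. Its image $U$ lies in $\{y<-2\}$. By Proposition \ref{PROP:MODEL}(3), the subset $C=j([-1,1]\times(0,1]\times\T)$ of $U$ is closed in $S\times\T$. Choose a smooth function $\chi:S\times\T\to[0,1]$ which equals $1$ on $C$ and has support in $U$. Regarding $\varepsilon$ as a function on the domain of $j$, set $f=\chi\cdot(\varepsilon\circ j^{-1})+1-\chi$.
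\end{proof}

\section{Chains of models and their diffeomorphism type}
\label{S:CHAINS}

We now multiply the model by closed manifolds and glue infinitely many copies in a row. Fix $n\geq3$.

\begin{definition}
A \emph{chain} is a sequence $\Sigma_1,\Sigma_2,\ldots$ of closed, connected, smooth $(n-3)$-manifolds, together with open embeddings
\[
\iota_i:(0,1)\times\Sigma_i\longrightarrow\T\times\Sigma_{i+1}.
\]
\end{definition}

Given a chain, put
\[
F_i=\T\times\Sigma_i,\qquad R_i=S\times F_i,\qquad R_i^+=S^+\times F_i.
\]
Define $J_i:R_i^+\to R_{i+1}$ by
\[
J_i(x,y,t,v)=\bigl(p(x,y,t),\,\iota_i(y,v)\bigr).
\]
By Proposition \ref{PROP:MODEL}(2), $J_i$ is an open embedding. Its image lies in $\{y<-2\}$, and so is disjoint from $R_{i+1}^+$.

Let $M$ be the space obtained from the disjoint union of the $R_i$ by identifying each $a\in R_i^+$ with $J_i(a)$. Each $R_i$ is an open subset of $M$. We have $R_i\cap R_{i+1}=R_i^+$, and $R_i\cap R_l=\emptyset$ if $|i-l|\geq2$. The $R_i$ give $M$ a smooth structure, although it is not yet clear that $M$ is Hausdorff. Note that
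\begin{equation}
\label{EQ:PARTITION}
M \text{ is the disjoint union of the sets } R_i\setminus R_i^+=R_i\cap\{y\leq0\}.
\end{equation}

To identify $M$, we squeeze $S$ into $S^+$. Let $\kappa(x)=(1-x^2)/2$, and let $\eta:\R\to(0,\infty)$ be a diffeomorphism with $\eta(u)=u$ for $u\geq1$. Then
\[
q(x,y)=\bigl(x,\ \kappa(x)\,\eta(y/\kappa(x))\bigr)
\]
is a diffeomorphism $S\to S^+$. It is the identity outside the set $\Delta=\{(x,y)\in S:y\leq\kappa(x)\}$. We obtain open embeddings
\[
e_i=J_i\circ(q\times\mathrm{id}_{F_i}):R_i\longrightarrow R_{i+1},
\]
with $e_i(R_i)=J_i(R_i^+)$.

\begin{proposition}
\label{PROP:LIMIT}
The space $M$ is a smooth, Hausdorff $n$-manifold, diffeomorphic to the direct limit of
\[
R_1\xrightarrow{\ e_1\ }R_2\xrightarrow{\ e_2\ }R_3\longrightarrow\cdots.
\]
\end{proposition}

\begin{proof}
Let $M_i=R_1\cup\cdots\cup R_i\subset M$. We construct diffeomorphisms $\Psi_i:M_i\to R_i$ such that $\Psi_i$ is the identity on $R_i^+$ and $\Psi_{i+1}|_{M_i}=e_i\circ\Psi_i$. This proves the proposition, because $M$ is the increasing union of the open sets $M_i$.

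Let $\Psi_1$ be the identity, and suppose that $\Psi_i$ has been defined. We claim that
\[
E=J_i\bigl((\Delta\cap S^+)\times F_i\bigr)
\]
is closed in $R_{i+1}$. Suppose that $a_\nu\in(\Delta\cap S^+)\times F_i$ and that $J_i(a_\nu)$ converges in $R_{i+1}$. By Proposition \ref{PROP:MODEL}(3), the $y$-coordinates of the $a_\nu$ are bounded below by some $\delta>0$. The set $(\Delta\cap\{y\geq\delta\})\times F_i$ is compact, so the limit lies in $E$. This proves the claim.

Consequently, $M_i$ and $R_{i+1}\setminus E$ form an open cover of $M_{i+1}$. Define $\Psi_{i+1}$ to be $e_i\circ\Psi_i$ on $M_i$ and the identity on $R_{i+1}\setminus E$. The intersection of these two sets is $(S^+\setminus\Delta)\times F_i\subset R_i^+$. On it, both $\Psi_i$ and $q\times\mathrm{id}$ are the identity, so $e_i\circ\Psi_i$ equals the gluing map $J_i$. Thus $\Psi_{i+1}$ is well defined, and it is a local diffeomorphism.

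It maps $M_i$ bijectively onto $J_i(R_i^+)$, and it is the identity on $M_{i+1}\setminus M_i=R_{i+1}\setminus J_i(R_i^+)$. Hence it is a diffeomorphism onto $R_{i+1}$. Finally, it is the identity on $R_{i+1}^+$, which is disjoint from $E$.
\end{proof}

We continue to write $\omega$ for the pullback to $R_i$ of the form \eqref{EQ:OMEGA}.

\begin{proposition}
\label{PROP:FOLIATION}
The forms $\omega$ on the $R_i$ define a closed $2$-form of rank two on $M$. The leaves of its kernel are precisely the compact submanifolds
\[
\{w\}\times F_i\subset R_i,\qquad w\in S\setminus S^+,\quad i\geq1.
\]
\end{proposition}

\begin{proof}
On the image of $J_i$ we have $\omega=dx\wedge dy$. Therefore $J_i^*\omega=p^*\sigma=\omega$ by Proposition \ref{PROP:MODEL}(1), and the forms agree on overlaps.

If $w\in S\setminus S^+$, then $dH$ vanishes at $w$, so $\{w\}\times F_i$ is an integral manifold of $\ker\omega$. It is compact, connected and of codimension two, and hence it is a leaf. By \eqref{EQ:PARTITION}, these leaves cover $M$.
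\end{proof}

\begin{remark}
The volume of the leaves is unbounded near each wall. Indeed, $Z(y)>0$ on $S^+\times\T$, so an orbit of $Z$ cannot close up there. Since $Z=\partial_t$ on the wall, an orbit starting in $S^+\times\T$ close to a given point of the wall winds many times around $\T$ before it leaves. The gluing closes up these long arcs inside the next piece.
\end{remark}

\section{Actions with compact orbits on Euclidean spaces}
\label{S:ACTIONS}

In this section we prove Theorem \ref{TH:MAIN}. The main case is that of codimension two. Let $k\geq1$ and $n=k+2$, and consider the chain given by
\[
\Sigma_i=\T^{k-1},\qquad \iota_i(u,t_2,\ldots,t_k)=(t_2,\ldots,t_k,u).
\]
For $k=1$, this means that $\Sigma_i$ is a point and $\iota_i$ is the inclusion of $(0,1)$ in $\T$. Every $R_i$ is a copy of $R=S\times\T^k$, and every $J_i$ is the map
\begin{equation}
\label{EQ:SHIFT}
J(x,y,t_1,\ldots,t_k)=\bigl(p(x,y,t_1),\,t_2,\ldots,t_k,\,y\bigr).
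\end{equation}
Let $M$ be the manifold of this chain, and write $e:R\to R$ for the common value of the $e_i$.

\begin{proposition}
\label{PROP:EUCLIDEAN}
The manifold $M$ is diffeomorphic to $\R^{k+2}$.
\end{proposition}

\begin{proof}
By \eqref{EQ:SHIFT}, the map $e$ moves each of the coordinates $t_2,\ldots,t_k$ one place to the left, and puts an element of $(0,1)$ in the last place. After $k$ iterations, all the torus coordinates lie in $(0,1)$. That is,
\[
e^k(R)\subset S\times(0,1)^k.
\]
The set on the right is open in $R$ and diffeomorphic to $\R^{k+2}$. Every compact subset of the direct limit in Proposition \ref{PROP:LIMIT} lies in one of its terms. It therefore lies in an open set diffeomorphic to $\R^{k+2}$, and Lemma \ref{L:UNION} applies.
\end{proof}

\begin{proposition}
\label{PROP:FIELDS}
There are commuting vector fields $X_1,\ldots,X_k$ on $M$ which form a basis of $\ker\omega$ at every point. The volume form $\mu$ associated with them by Lemma \ref{L:VOLUME} has infinite total volume.
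\end{proposition}

\begin{proof}
On $R$ consider the vector fields
\[
Z_1=\partial_{t_1}-H_y\,\partial_x+H_x\,\partial_y,\qquad Z_a=\partial_{t_a}\quad(2\leq a\leq k).
\]
They form a basis of $\ker\omega$. With $f$ as in Lemma \ref{L:SPEED}, put
\[
Y_a=Z_a\quad(1\leq a<k),\qquad Y_k=f(w,t_k)\,Z_k.
\]
On $\{y>-2\}$ we have $Y_a=Z_a$ for all $a$, and these fields commute because their coefficients depend only on $w$. On $\{y<0\}$ we have
\begin{equation}
\label{EQ:NEGATIVE}
Y_a=\partial_{t_a}\quad(1\leq a<k),\qquad Y_k=f(w,t_k)\,\partial_{t_k},
\end{equation}
and these fields commute as well. Thus the $Y_a$ commute on all of $R$.

We next compute the effect of $J$. Its domain lies in $\{y>0\}$, where $Y_a=Z_a$, and its image lies in the region where \eqref{EQ:NEGATIVE} holds. For $2\leq a\leq k$, formula \eqref{EQ:SHIFT} gives
\[
J_*Y_a=\partial_{t_{a-1}}=Y_{a-1}.
\]
The field $Y_1$ annihilates $p(x,y,t_1)$ by Proposition \ref{PROP:MODEL}(1). It also annihilates $t_2,\ldots,t_k$, and $Y_1(y)=\varepsilon(y)$. Hence
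\[
dJ\bigl(Y_1(x,y,t_1,\ldots,t_k)\bigr)=\varepsilon(y)\,\partial_{t_k}=f\bigl(p(x,y,t_1),y\bigr)\,\partial_{t_k}.
\]
The last expression is the value of $Y_k$ at the image point. Reading indices modulo $k$, we conclude that $J_*Y_a=Y_{a-1}$ for all $a$. Therefore the formulas
\[
X_a=Y_{a-i}\quad\text{on } R_i
\]
agree on overlaps, and they define the required vector fields on $M$.

On $R_i\cap\{-1<y<0\}$, the $X_a$ are a permutation of the $\partial_{t_a}$. So on this set $\mu=\pm\,dx\wedge dy\wedge dt_1\wedge\cdots\wedge dt_k$, and its volume is $2(2\pi)^k$. By \eqref{EQ:PARTITION}, these sets are pairwise disjoint for $i\geq1$. Hence the total volume is infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH:MAIN}]
The orbits of a smooth, locally free action of $\R^k$ are the leaves of a $k$-dimensional foliation, so (3) implies (2). A foliation as in (2) cannot have $k=n$, since $\R^n$ is not compact, and it cannot have $k=n-1$, by Lemma \ref{L:CODIM_ONE}. Thus (2) implies (1).

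It remains to show that (1) implies (3). Assume first that $n=k+2$. The vector fields of Proposition \ref{PROP:FIELDS} are tangent to the leaves of $\ker\omega$, which are compact by Proposition \ref{PROP:FOLIATION}. They are therefore complete, and they generate a smooth, locally free action of $\R^k$ on $M$. Each orbit is open in its leaf and the leaves are connected, so the orbits are exactly the leaves.

By Lemma \ref{L:VOLUME}, the action preserves $\mu$. By Propositions \ref{PROP:EUCLIDEAN} and \ref{PROP:FIELDS} and Theorem \ref{TH:GS}, there is a diffeomorphism $M\to\R^{k+2}$ taking $\mu$ to the standard volume form. Transporting the action by this diffeomorphism gives (3).

If $n>k+2$, we take the product of this action with the trivial action on $\R^{n-k-2}$.
\end{proof}

\section{Compact foliations with other leaves and on other manifolds}
\label{S:OTHER}

Propositions \ref{PROP:LIMIT} and \ref{PROP:FOLIATION} hold for an arbitrary chain. To prove Theorem \ref{TH:OTHER}, we only need to choose the chain so that the direct limit is the desired manifold.

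\begin{proof}[Proof of Theorem \ref{TH:OTHER}]
We begin with (1). The hypersurface $\Sigma_i\subset\R^{n-2}$ is two-sided, so it has a tubular neighborhood diffeomorphic to $(0,1)\times\Sigma_i$. Choose an open subset $O_{i+1}$ of $\T\times\Sigma_{i+1}$ diffeomorphic to $\R^{n-2}$, and let $\iota_i$ be the composition
\[
(0,1)\times\Sigma_i\longrightarrow\R^{n-2}\cong O_{i+1}\subset\T\times\Sigma_{i+1}.
\]
For this chain, $e_i(R_i)\subset S\times O_{i+1}\cong\R^n$. By Proposition \ref{PROP:LIMIT} and Lemma \ref{L:UNION}, $M$ is diffeomorphic to $\R^n$. Proposition \ref{PROP:FOLIATION} gives the required foliation.

For (2), we may assume that $W$ is connected. If $W$ is compact, we pull back to $W\times\R^3$ the $2$-form on $\R^3$ constructed in Section \ref{S:ACTIONS} for $k=1$. The leaves of its kernel are the products of $W$ with circles.

Assume now that $W$ is not compact. Choose compact, connected submanifolds $W_i$ and $W_i'$ of codimension zero which exhaust $W$ and satisfy
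\[
W_i\subset\Int W_i',\qquad W_i'\subset\Int W_{i+1}.
\]
Put $O_i=\Int W_i$. Let $\Sigma_i$ be the boundary of $[\frac13,\frac23]\times W_i'$, with the corners rounded away from $[\frac13,\frac23]\times W_i$. It is a closed, two-sided hypersurface of $(0,1)\times O_{i+1}$, and it is connected because $\partial W_i'\neq\emptyset$. It contains $\{\frac13\}\times O_i$ as an open subset, which we identify with $O_i$.

The normal exponential map of a product metric on $(0,1)\times W$ gives an open embedding $\iota_i:(0,1)\times\Sigma_i\to(0,1)\times O_{i+1}$ such that, for some $\delta_i>0$,
\begin{equation}
\label{EQ:COLLAR}
\iota_i(u,v)=\bigl(\tfrac13+\delta_i(u-\tfrac12),\,v\bigr)\qquad\text{for } v\in O_i.
\end{equation}
Since $(0,1)\times O_{i+1}$ is an open subset of $\T\times\Sigma_{i+1}$, these data form a chain.

Let $B=S\times(0,1)$, which is diffeomorphic to $\R^3$, and let $V_i=B\times O_i\subset R_i$. Then $e_i(R_i)\subset V_{i+1}$, so the direct limit of the $R_i$ is also the direct limit of the $V_i$. By \eqref{EQ:COLLAR}, the restriction of $e_i$ to $V_i$ has the form
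\[
(b,v)\longmapsto(\beta_i(b),v),
\]
where $\beta_i:B\to B$ is an open embedding. Hence $M$ is diffeomorphic to the product of $\bigcup_iO_i=W$ with the direct limit of the maps $\beta_i$. That limit is diffeomorphic to $\R^3$ by Lemma \ref{L:UNION}. Thus $M$ is diffeomorphic to $W\times\R^3$, and Proposition \ref{PROP:FOLIATION} completes the proof.
\end{proof}

\end{document}
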